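\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\g}{\mathfrak g}
\newcommand{\C}{\mathbb C}
\newcommand{\bX}{\mathbf X}
\newcommand{\bY}{\mathbf Y}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\lact}{\mathbin{\rightharpoonup}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]

\title{The realization of Lie algebras by matrices of subexponential size}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that a Lie algebra of dimension $n$ over a field of
characteristic $0$ has a faithful representation of dimension at most
$\exp(Cn^{3/4})$, where $C$ is an absolute constant. The general bounds
previously known in Ado's theorem are exponential in $n$. The
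representation is a space of polynomials in the dual of an enveloping
algebra. It is small because every nilpotent Lie algebra of dimension $n$
has a filtration with weights in $(0,2]$, of which at most
$600\,t^{1/3}n$ lie in $(0,t]$, for each $t>0$. It follows also that such an
algebra has an abelian section of dimension at least $n/64$.
\end{abstract}

\section{Introduction}\label{section:introduction}
This paper shows that the matrices in Ado's theorem need not have
exponential size. For a finite dimensional Lie algebra $\g$ over a field
$k$ of characteristic $0$, let $\mu(\g)$ be the least dimension of a
faithful $\g$-module. Ado's theorem \cite{Ado} says that $\mu(\g)$ is
finite. Our estimate for it rests on the following notion. A
\emph{weighting} of $\g$ consists of
\begin{enumerate}
\item a basis $e_1,\ldots,e_n$ of $\g$;
\item real numbers $w_1,\ldots,w_n$, the \emph{weights}, such that each
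$[e_i,e_j]$ lies in the span of the $e_l$ with $w_l\ge w_i+w_j$.
\end{enumerate}
We will show that every nilpotent Lie algebra has a weighting withbounded positive weights, few of which are small.

The number $\mu(\g)$ has a meaning for control systems. If vector fields
$E_1,\ldots,E_M$ generate a finite dimensional Lie algebra $\g$, then the system
\[
\dot x(t)=\sum_{i=1}^M u_i(t)E_i(x(t))
\]
is locally the image of an invariant system on a Lie group. A faithful
representation turns the latter into a bilinear system of matrices, and
$\mu(\g)$ is the least size of these matrices. Grossman and Larson
\cite{GL} realize an input-output map inside the dual $H^*$ of an
enveloping algebra $H$. They choose a Poincar\'e--Birkhoff--Witt basis
suited to the map, identify $H^*$ with a power series algebra on which the
primitive elements act as derivations, and cut out the realization as the
annihilator $J^\perp$ of a left ideal $J$ spanned by basis monomials. Our module
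has a similar form, with a basis suited to a weighting. The space $J^\perp$
is then finite dimensional, and the work lies in finding a weighting for
which it is small.

The problem of bounding $\mu(\g)$ begins with Birkhoff \cite{Birkhoff}, who
truncated the enveloping algebra to get $\mu(\g)\le 1+n+\cdots+n^c$ for
$\g$ nilpotent of dimension $n$ and class $c$. De Graaf \cite{deGraaf}
improved this to $\binom{n+c}{c}$. Burde \cite{Burde} obtained the bound
$3\cdot 2^n/\sqrt n$, which does not involve the class. Using a
construction of Neretin \cite{Neretin}, Burde and Moens \cite{BM} extended
it, with an additional term at most $n$, to arbitrary complex Lie algebras;
they also truncate along filtrations other than the lower central series.
Zozaya \cite{Zozaya} treats principal ideal domains. The work closest to
ours is that of Moens \cite{Moens}, who bounds $\mu(\g)$ in terms of the
class and the codimension of a nilpotent ideal. His bound is
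subexponential when both are small compared with $n$. We prove that a nilpotent
Lie algebra always has such an ideal. To our knowledge, no bound of the form
$2^{o(n)}$ was known for all nilpotent Lie algebras.

Our results are upper bounds only, and we do not determine the exact order
of growth. The bound $n+1$ suggested by Milnor's work on affine manifolds
\cite{Milnor} was disproved by Benoist \cite{Benoist} and by Burde and
Grunewald \cite{BG}. The question of a polynomial bound, raised for
instance in \cite{CR} and \cite{GW}, is not treated here.

The weighting we use is Kempf's optimal filtration \cite{Kempf} of the Lie
bracket. Its relation to the moment map is due to Kirwan \cite{Kirwan} and
Ness \cite{Ness}, and the resulting metric Lie algebras are the
nilsolitons studied by Heber \cite{Heber} and Lauret \cite{Lauret1},
\cite{Lauret2}. Thus Lemmas~\ref{canonical} and~\ref{soliton} below, and
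the positivity in Lemma~\ref{range}, are known; we include their short
proofs. The main new step is a count of the small weights of a nilsoliton.
It uses an extension to several matrices of Henrici's inequality for the
departure from normality \cite{Henrici}, which we prove by a
positive commutator argument in the manner of Morawetz \cite{Morawetz}.

We now fix notation. The \emph{filtration} of a weighting consists of
the subspaces
\[
\g_{\ge t}=\operatorname{span}\{\,e_i\mid w_i\ge t\,\},\qquad t\in\mathbb R.
\]
We define $\g_{>t}$ similarly. The condition on the weights is equivalent
to $[\g_{\ge s},\g_{\ge t}]\subseteq\g_{\ge s+t}$ for all $s$ and $t$, so
it depends only on the filtration. A weighting is
\emph{characteristic} if every derivation of $\g$ preserves its
filtration. We write $N(t)$ for the number of indices $i$ with $w_i\le t$.

We prove the following result.

\begin{theorem}\label{maintheorem}
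There is an absolute constant $C$ such that the following statements hold
for every Lie algebra $\g$ of finite dimension $n\ge1$ over a field of
characteristic~$0$.
\begin{enumerate}
\item\label{Item1} If $\g$ is nilpotent, it has a characteristic weighting
with all weights in $(0,2]$ and
\[
N(t)\le 600\,t^{1/3}n\qquad\text{for all } t>0.
\]
\item\label{Item2} If $\g$ is nilpotent, then for every integer $s\ge1$ it
has an ideal of class at most $s$ and codimension at most $800\,n/s^{1/3}$.
\item\label{Item3} In all cases, $\mu(\g)\le\exp(Cn^{3/4})$. If $\g$ is
nilpotent, there is a faithful representation by nilpotent matrices whose
dimension satisfies this bound.
\end{enumerate}
\end{theorem}

Section~\ref{section:proof} contains the proof. In
Section~\ref{section:examples} we apply the theorem to nilpotent groups
and to abelian sections, and examine its exponents.

\section{Proof of Main Theorem}\label{section:proof}
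We begin with part~(\ref{Item1}) over $\C$. Call $\sum_i(w_i-1)^2$ the
\emph{energy} of a weighting.

\begin{lemma}\label{canonical}
A finite dimensional complex Lie algebra has a weighting of least energy.
All such weightings have the same filtration, and they are characteristic.
\end{lemma}

\begin{proof}
For a fixed basis, the admissible vectors $w\in\mathbb R^n$ form a closed
convex cone. It is defined by one inequality $w_l\ge w_i+w_j$ for each
nonzero structure constant. Only finitely many cones occur, so the least
energy is attained. Any two filtrations of a finite dimensional vector
space have a common adapted basis. If both have least energy, then their
weight vectors in this basis are both the point of its cone nearest to
$(1,\ldots,1)$, so the filtrations agree. By uniqueness, the filtration is
preserved by all automorphisms, and hence by all derivations.
\end{proof}

Let $V$ be a Hermitian space of dimension $n$, with inner product linear in
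the first argument. We give $\End V$ the inner product
$\ip AB=\tr(AB^*)$; all norms of operators below are the associated
Hilbert--Schmidt norms. If $\sigma$ is an alternating bilinear map on $V$
with values in $V$ or in $\C$, we put
$\|\sigma\|^2=\sum_{i<j}|\sigma(v_i,v_j)|^2$, where $\{v_i\}$ is an
orthonormal basis. The group $GL(V)$ acts on these maps. The derived
actions on a $V$-valued map $\nu$ and a scalar map $\omega$ are
\begin{align*}
(A\cdot\nu)(x,y)&=A\nu(x,y)-\nu(Ax,y)-\nu(x,Ay),\\
(A\cdot\omega)(x,y)&=-\omega(Ax,y)-\omega(x,Ay).
\end{align*}
In both cases the action of $A^*$ is adjoint to that of $A$.

By a \emph{soliton} we mean a nilpotent Lie bracket $\nu$ on $V$, together
with a Hermitian derivation $D$ of $\nu$, such that
\begin{equation}\label{SolitonEquation}
\ip{A\cdot\nu}{\nu}=\tr\bigl((D-1)A\bigr)\qquad\text{for all }A\in\End V.
\end{equation}
The eigenvalues of $D$ are called the weights of the soliton.

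\begin{lemma}\label{soliton}
Let $\g$ be a nilpotent complex Lie algebra with a weighting of least
energy. Then there is a soliton with the same weights, counted with
multiplicity.
\end{lemma}

\begin{proof}
Let $V_t=\g_{\ge t}/\g_{>t}$ and $V=\bigoplus V_t$. The induced bracket
$\nu_0$ on $V$ is nilpotent, and the operator $D$ which multiplies $V_t$ by
$t$ is a derivation of it. Choose an inner product making the $V_t$
orthogonal. For $g\in GL(V)$ commuting with $D$, define
\[
f(g)=\|g\nu_0\|^2-2\sum_t(t-1)\log\bigl|\det(g|_{V_t})\bigr|.
\]

We claim that $f$ is bounded below. By polar decomposition we may assume
$g=e^A$, with $A$ Hermitian and commuting with $D$. Take an orthonormal
basis $v_i\in V_{w_i}$ with $Av_i=a_iv_i$, and let $c_{ij}^l$ be the
structure constants of $\nu_0$ in it. Then
\[
f(e^A)=\sum_{i<j}\sum_l|c_{ij}^l|^2e^{2(a_l-a_i-a_j)}-2\sum_i(w_i-1)a_i.
\]
Lift the $v_i$ to a basis of $\g$. The vector $w$ minimizes the energy on
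the cone of this basis, and the inequalities which are tight at $w$ are
exactly those with $c_{ij}^l\ne0$. By Farkas' lemma there are numbers
$\lambda_{ij}^l\ge0$, indexed by these triples, such that
\[
\sum_i(w_i-1)a_i=\sum\lambda_{ij}^l(a_l-a_i-a_j)
\qquad\text{for all }a\in\mathbb R^n.
\]
For all nearby bases, the numbers $|c_{ij}^l|^2$ belonging to these triples
exceed some $\gamma>0$. For such bases $f(e^A)$ is at least a sum of terms
$\gamma e^{2y}-2\lambda_{ij}^ly$, each of which is bounded below as a
function of $y$. The set of orthonormal bases with $v_i\in V_{w_i}$ is
compact, and the claim follows.

Choose $g_m$ with $f(g_m)\to\inf f$, and put $\nu_m=g_m\nu_0$. For
Hermitian $A$ commuting with $D$, the inequality $f(e^Ag_m)\ge\inf f$ gives
\[
\|e^A\nu_m\|^2-2\tr\bigl((D-1)A\bigr)\ge\|\nu_m\|^2-o(1).
\]
For $A=1$ the first term is $e^{-2}\|\nu_m\|^2$, so the $\nu_m$ are
bounded. Let $\nu$ be a limit point. It is a nilpotent Lie bracket with
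$D\cdot\nu=0$, and $\|e^A\nu\|^2-2\tr((D-1)A)$ has a minimum at $A=0$.
Differentiating and extending linearly proves (\ref{SolitonEquation}) for
all $A$ commuting with $D$. If $[D,A]=tA$ with $t\ne0$, both sides of
(\ref{SolitonEquation}) vanish. So it holds for all $A$.
\end{proof}

We record two identities for a soliton, whose bracket we now write as
$[x,y]$. For $x\in V$ let $\omega_x(u,v)=\ip{[u,v]}{x}$. Applying
(\ref{SolitonEquation}) to the orthogonal projection onto $\C x$ gives
\begin{equation}\label{Ricci}
\|\omega_x\|^2-\|\ad x\|^2=\ip{(D-1)x}{x}.
\end{equation}
Next let $X$ be a derivation with $[D,X]=wX$. Since $X\cdot\nu=0$,
\begin{equation}\label{Adjoint}
\|X^*\cdot\nu\|^2=\ip{[X,X^*]\cdot\nu}{\nu}=\tr\bigl(D[X,X^*]\bigr)=w\|X\|^2.
\end{equation}
Thus the adjoint of a derivation of small weight is nearly a derivation.

\begin{lemma}\label{range}
The weights of a soliton lie in $(0,2]$.
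\end{lemma}

\begin{proof}
Let $z$ be a unit vector with $Dz=wz$. Suppose $w\le0$. Then $X=\ad z$ is
nonzero by (\ref{Ricci}), and $X^*$ is a derivation by (\ref{Adjoint}). The
operator $[X^*,X]=\ad(X^*z)$ is Hermitian and nilpotent, hence zero. So $X$
is normal and nilpotent, hence zero. This contradiction shows that $w>0$.

Put $\omega=\omega_z$. If $\omega=0$, then $w\le1$ by (\ref{Ricci}). Assume
$\omega\ne0$. For an orthonormal basis $\{v_i\}$ let $Y_i=\ad v_i$ and
$z_i=Y_i^*z$. The Jacobi identity gives $Y_i\cdot\omega=-\omega_{z_i}$.
Since $\omega(v_i,v)=\ip{v}{z_i}$, we have
\begin{equation}\label{FormIdentity}
\ip{A\cdot\omega}{\omega}=-\sum_i\ip{Az_i}{z_i}\qquad\text{for }A\in\End V.
\end{equation}
The operator $S=\sum_i[Y_i,Y_i^*]$ satisfies
$\ip{Sx}{x}=2\|\omega_x\|^2-\|\ad x\|^2$. Using (\ref{FormIdentity}), then
(\ref{Ricci}), and then (\ref{FormIdentity}) again, we find
\begin{align*}
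0\le\sum_i\|Y_i^*\cdot\omega\|^2
&=\sum_i\|Y_i\cdot\omega\|^2+\ip{S\cdot\omega}{\omega}
=\sum_i\bigl(\|\ad z_i\|^2-\|\omega_{z_i}\|^2\bigr)\\
&=-\sum_i\ip{(D-1)z_i}{z_i}=\ip{(D-1)\cdot\omega}{\omega}.
\end{align*}
Now $D$ acts on $\omega$ as $-w$, and the identity operator acts as $-2$.
So the last expression is $(2-w)\|\omega\|^2$, and $w\le2$.
\end{proof}

We will deduce from (\ref{Adjoint}) that the inner derivations of small
weight nearly commute with each other's adjoints. The next lemma limits the
number of operators which can do so. It involves no Lie algebra. For $r=1$
it is, up to the constant, a case of Henrici's inequality.

\begin{lemma}\label{commutators}
Let $D$ be a Hermitian operator on a space $V$ of dimension $n$, and let
$w>0$. Let $X_1,\ldots,X_r$, with $1\le r\le n$, be orthonormal elements of
$\End V$ such that $[D,X_a]=w_aX_a$ and $w<w_a\le2w$. Then
\[
\sum_{a,b}\|[X_a^*,X_b]\|^2\ge\frac{r^4}{400^2\,n^3}.
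\]
\end{lemma}

\begin{proof}
Denote the left side by $\varepsilon^2$, with $\varepsilon\ge0$. Put
\[
M=\sum_aX_aX_a^*,\qquad M_1=\sum_aX_a^*X_a,\qquad\tau=\|M\|.
\]
Since $\tr M=r$, we have $\tau\ge r/\sqrt n$. If $\varepsilon>\tau/10$, the
lemma follows from $r\le n$. So assume $\varepsilon\le\tau/10$. Summing the
identity $\|[X^*,Y]\|^2=\|[X,Y]\|^2+\tr([X,X^*][Y,Y^*])$ gives
\begin{equation}\label{Bochner}
\varepsilon^2=\sum_{a,b}\|[X_a,X_b]\|^2+\|M-M_1\|^2.
\end{equation}
We give families of operators the direct sum inner product. For a family
$U=(U_{ab})$, write $U'$ for the family $(U_{ba})$. Let $T_{ab}=X_bX_a$.
Then $\|T\|^2=\tr(MM_1)$, which differs from $\tau^2$ by at most
$\varepsilon\tau$. Hence
\begin{equation}\label{TBounds}
0.9\,\tau\le\|T\|\le1.1\,\tau,\qquad\|T-T'\|\le\varepsilon.
\end{equation}

Let $\{v_i\}$ be an orthonormal basis with $Dv_i=d_iv_i$. Let $\xi_{ji}$ be
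the row vector of length $r$ formed by the $(j,i)$ entries of
$X_1,\ldots,X_r$. It vanishes unless $d_i+w<d_j\le d_i+2w$. Orthonormality
says that $\sum_{i,j}\xi_{ji}^*\xi_{ji}$ is the $r\times r$ identity
matrix. Define $r\times r$ matrices
\begin{align*}
F(t)&=\sum_{i:\ d_i\le t+w}\ \sum_j\xi_{ji}^*\xi_{ji},\\
G(t)&=F(t+w)-F(t)=\sum_{i:\ t+w<d_i\le t+2w}\ \sum_j\xi_{ji}^*\xi_{ji}.
\end{align*}
Then $F$ is nondecreasing, and $0\le F(t)\le1$.

For a matrix function $\Phi$ of this kind, let $\Phi(D)$ be the operator on
$\C^r\otimes V$ which acts on $\C^r\otimes v_i$ as $\Phi(d_i)$. Regard the
row $\bX=(X_1,\ldots,X_r)$ as a map $\C^r\otimes V\to V$. Then
$\bX\Phi(D)$ is again a row of operators, and its $(j,i)$ entries form the
vector $\xi_{ji}\Phi(d_i)$. Products and commutators of a row with an
element of $\End V$ are taken componentwise. We will estimate
\[
Q=\sum_b\ip{X_b\bX G(D)}{X_b\bX}
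\]
from above and from below.

\emph{The upper bound.} Let $\bY=\bX F(D)$. Since $X_b$ raises the
eigenvalues of $D$ by $w_b$, we have $\bY X_b=\bX X_bF(D+w_b)$, and so
\[
X_b\bX\bigl(F(D+w_b)-F(D)\bigr)=[X_b,\bX]F(D+w_b)-[X_b,\bY].
\]
Also $F(D+w_b)-F(D)\ge G(D)$, because $w_b>w$. Take the inner product with
$X_b\bX$ and sum over $b$. This gives
\[
Q\le\varepsilon\|T\|+\Bigl|\sum_b\ip{\bY}{[X_b^*,X_b\bX]}\Bigr|.
\]
By the Leibniz rule the last sum equals
\[
\ip{\bY\bX^*}{M_1-M}+\sum_b\ip{X_b^*\bY}{[X_b^*,\bX]}.
\]
We have $0\le\bY\bX^*=\bX F(D)\bX^*\le M$, so $\|\bY\bX^*\|\le\tau$. We
also have $\sum_b\|X_b^*\bY\|^2\le\sum_b\|X_b^*\bX\|^2=\tau^2$. By
(\ref{Bochner}) and the Cauchy--Schwarz inequality, each of the two terms
has absolute value at most $\varepsilon\tau$. Therefore
\begin{equation}\label{Upper}
Q\le4\varepsilon\tau.
\end{equation}

\emph{The lower bound.} Put $\eta=\tau^2/(4r)$. Let $\Pi(t)$ be the
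spectral projection of $G(t)$ for the eigenvalues at most $\eta$. Write
$\bZ=\bX\Pi(D)=(Z_1,\ldots,Z_r)$, with entry vectors
$\zeta_{ji}=\xi_{ji}\Pi(d_i)$, and let $U_{ab}=X_bZ_a$. Since
$1-\Pi(t)\le G(t)/\eta$,
\begin{equation}\label{Distance}
\|T-U\|^2\le Q/\eta.
\end{equation}
Expanding in matrix entries, we obtain
\[
\ip{U}{U'}=\sum_{a,b}\ip{X_bZ_a}{X_aZ_b}
=\sum_{i,j,j',l}(\zeta_{ji}\xi_{lj'}^*)(\xi_{lj}\zeta_{j'i}^*).
\]
The sum may be restricted to indices for which $d_j$ and $d_{j'}$ both lie
in $(d_i+w,d_i+2w]$. Interchanging $j$ and $j'$ preserves this range and
interchanges the absolute values of the two factors. So the
Cauchy--Schwarz inequality, applied on this range, gives
\[
|\ip{U}{U'}|\le\sum|\zeta_{ji}\xi_{lj'}^*|^2
=\sum_{i,j}\zeta_{ji}G(d_i)\zeta_{ji}^*\le\eta r=\tau^2/4.
\]
If we had $\|T-U\|\le\tau/5$, then (\ref{TBounds}) would give
$\|U\|\ge0.7\,\tau$ and $\|U-U'\|\le0.5\,\tau$, and hence
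\[
\operatorname{Re}\ip{U}{U'}=\|U\|^2-\tfrac12\|U-U'\|^2\ge0.365\,\tau^2.
\]
This is impossible. So $\|T-U\|>\tau/5$, and (\ref{Distance}) gives
$Q\ge\tau^4/(100r)$.

Comparing this with (\ref{Upper}), we conclude that
\[
\varepsilon\ge\frac{\tau^3}{400\,r}\ge\frac{r^2}{400\,n^{3/2}}.\qedhere
\]
\end{proof}

\begin{lemma}\label{count}
For every $t>0$, a soliton of dimension $n$ has at most $600\,t^{1/3}n$
weights in $(0,t]$, counted with multiplicity.
\end{lemma}

\begin{proof}
Let $0<w\le1/4$, and let $r$ be the number of weights in $(w,2w]$. Distinct
eigenspaces of $D$ are orthogonal for the Hermitian form
$\ip{\ad x}{\ad y}$. We can therefore choose orthonormal eigenvectors
$x_1,\ldots,x_r$, with weights $w_a\in(w,2w]$, for which the $\ad x_a$ are
orthogonal. By (\ref{Ricci}), $\|\ad x_a\|^2\ge1-w_a\ge1/2$. Put
$X_a=\ad x_a/\|\ad x_a\|$ and $\sigma_a=X_a^*\cdot\nu$. By
(\ref{Adjoint}), $\|\sigma_a\|^2=w_a\le2w$.

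Suppose $w_b\le w_a$. Then $X_a^*x_b$ has weight $w_b-w_a\le0$, so it is
zero by Lemma~\ref{range}. Consequently
\[
\sigma_a(x_b,\cdot\,)=[X_a^*,\ad x_b]-\ad(X_a^*x_b)=[X_a^*,\ad x_b].
\]
Since $\sum_b\|\sigma_a(x_b,\cdot\,)\|^2\le2\|\sigma_a\|^2$, it follows that
\[
\sum_{b:\ w_b\le w_a}\|[X_a^*,X_b]\|^2\le4\|\sigma_a\|^2\le8w.
\]
The operators $[X_a^*,X_b]$ and $[X_b^*,X_a]$ are adjoint, so they have the
same norm. Hence $\sum_{a,b}\|[X_a^*,X_b]\|^2\le16wr$.
Lemma~\ref{commutators} now gives $r^3\le16\cdot400^2wn^3$, and so
$r\le137\,w^{1/3}n$.

For $t\le1/2$, sum this over $w=t/2,t/4,\ldots$ and use
$\sum_{j\ge1}2^{-j/3}<4$. For $t>1/2$ the assertion is trivial.
\end{proof}

Lemmas~\ref{canonical}, \ref{soliton}, \ref{range} and~\ref{count} prove
part~(\ref{Item1}) over $\C$. Over an arbitrary field $k$ of characteristic
$0$, write $\g=\g_0\otimes_{k_0}k$ with $k_0$ finitely generated over
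$\mathbb Q$, and embed $k_0$ in $\C$. The filtration of least energy on
$\g_0\otimes_{k_0}\C$ is unique, so it is preserved by all automorphisms of
$\C$ over $k_0$. Their fixed field is $k_0$, so the filtration is defined
over $k_0$. Extend it to $\g$. It is characteristic there, because the
derivations of $\g$ are spanned by those of $\g_0$. This proves
part~(\ref{Item1}).

For part~(\ref{Item2}), take $t=2/(s+1)$. Since the weights are positive,
$\g_{>t}$ is an ideal. A bracket of $s+1$ of its elements lies in
$\g_{>2}=0$, and its codimension is $N(t)\le800\,n/s^{1/3}$.

We turn to part~(\ref{Item3}). Let $\g$ be nilpotent, with a weighting as
in part~(\ref{Item1}), and let $H=U(\g)$. The monomials
$e^\alpha=e_1^{\alpha_1}\cdots e_n^{\alpha_n}$ form a basis of $H$. As in
\cite{GL}, identify $H^*$ with $k[[x_1,\ldots,x_n]]$, so that
$x^\alpha/\alpha!$ is dual to $e^\alpha$. An element $y\in\g$ acts on $H^*$
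as the derivation $(y\lact p)(h)=p(hy)$. Put
$w(\alpha)=\sum_i\alpha_iw_i$, and define
\[
J=\operatorname{span}\{\,e^\alpha\mid w(\alpha)>2\,\}.
\]
The annihilator $J^\perp\subseteq H^*$ is the space of polynomials spanned
by the $x^\alpha$ with $w(\alpha)\le2$.

\begin{lemma}\label{realization}
With this notation, the following hold.
\begin{enumerate}
\item $J^\perp$ is a faithful $\g$-module, on which $\g$ acts by nilpotent
operators.
\item The action extends to every semidirect product
$\mathfrak q\ltimes\g$, and the kernel of the extension lies in
$\mathfrak q$.
\item $\dim J^\perp\le\exp(C_1n^{3/4})$ for an absolute constant $C_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Reordering a product $e_{i_1}\cdots e_{i_m}$ expresses it in terms of
monomials $e^\alpha$ with $w(\alpha)\ge w_{i_1}+\cdots+w_{i_m}$. So $J$ is
a two-sided ideal, and it contains all sufficiently long products. Since
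the weighting is characteristic, $J$ is also stable under the extension to
$H$ of any derivation of $\g$. The formula
\[
(q+y)\cdot p=y\lact p-p\circ q,\qquad q\in\mathfrak q,\ y\in\g,
\]
therefore defines an action of $\mathfrak q\ltimes\g$ on $J^\perp$, in
which $\g$ acts nilpotently. Each $x_i$ lies in $J^\perp$, because
$w_i\le2$, and $((q+y)\cdot x_i)(1)=x_i(y)$. This proves the first two
statements.

For any $\beta>0$,
\[
\dim J^\perp\le\sum_\alpha e^{\beta(2-w(\alpha))}
=e^{2\beta}\prod_i\bigl(1-e^{-\beta w_i}\bigr)^{-1}.
\]
Since $-\log(1-e^{-\beta w})=\int_w^\infty\beta(e^{\beta t}-1)^{-1}dt$, we
get
\begin{align*}
\log\dim J^\perp&\le2\beta+\int_0^\infty\frac{\beta N(t)}{e^{\beta t}-1}\,dt\\
&\le2\beta+600\,n\beta^{-1/3}\int_0^\infty\frac{u^{1/3}}{e^u-1}\,du.
\end{align*}
The last integral converges. Taking $\beta=n^{3/4}$ proves the third
statement.
\end{proof}

The passage to arbitrary Lie algebras uses the classical splitting
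construction, as in \cite{Neretin} and \cite{BM}.

\begin{lemma}\label{splitting}
A Lie algebra $\g$ of dimension $n$ over $k$ embeds in a semidirect product
$\mathfrak q\ltimes\mathfrak m$, where $\mathfrak q$ is reductive,
$\mathfrak m$ is nilpotent, and both have dimension at most $n$.
\end{lemma}

\begin{proof}
Let $\g=\mathfrak s\ltimes\mathfrak r$ be a Levi decomposition, and let
$\mathfrak n$ be the largest nilpotent ideal, so that
$[\g,\mathfrak r]\subseteq\mathfrak n$. Let $\mathfrak z$ be the
centralizer of $\mathfrak s$ in $\mathfrak r$, and let $\mathfrak c$ be a
Cartan subalgebra of $\mathfrak z$. From
$\mathfrak r=\mathfrak z+[\mathfrak s,\mathfrak r]$ and
$\mathfrak z=\mathfrak c+[\mathfrak z,\mathfrak z]$ we get
$\mathfrak r=\mathfrak c+\mathfrak n$.

For $x\in\mathfrak c$ let $d(x)$ be the semisimple part of $\ad_\g x$. Over
an algebraic closure, $d(x)$ acts on each generalized weight space of
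$\mathfrak c$ by the value of the weight at $x$. So $d$ is linear, and
$\mathfrak t=d(\mathfrak c)$ is an abelian algebra of derivations which
kill $\mathfrak s$ and map $\g$ into $\mathfrak n$. In
$\mathfrak t\ltimes\g$ put
\[
\mathfrak q=\mathfrak s\oplus\mathfrak t,\qquad
\mathfrak m=\mathfrak n+\{\,x-d(x)\mid x\in\mathfrak c\,\}.
\]
All brackets with $\mathfrak t+\mathfrak r$ lie in $\mathfrak n$, so
$\mathfrak m$ is a solvable ideal. It is spanned by ad-nilpotent elements,
so it is nilpotent by Lie's theorem. We have
$\mathfrak q+\mathfrak m=\mathfrak t\ltimes\g$, and
$\mathfrak q\cap\mathfrak m=0$ because $d$ vanishes on
$\mathfrak c\cap\mathfrak n$. Finally, $\dim\mathfrak m=\dim\mathfrak r$
and $\dim\mathfrak t\le\dim\mathfrak r$.
\end{proof}

The reductive algebra $\mathfrak q$ has a faithful module of dimension at
most $n$: take the adjoint module of its semisimple part, and let its
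center act by diagonal matrices on a second summand. Add to it the module
which Lemma~\ref{realization} provides for $\mathfrak m$. The sum is
faithful for $\mathfrak q\ltimes\mathfrak m$, and so
\[
\mu(\g)\le n+\exp(C_1n^{3/4}).
\]
This proves part~(\ref{Item3}), and with it Theorem~\ref{maintheorem}.

\section{Examples}\label{section:examples}
We give four examples. The first two apply Theorem~\ref{maintheorem} to
questions from group theory. The last two show how far its exponents could
be improved.

\paragraph{Example 1.}
Let $\Gamma$ be a finitely generated torsion-free nilpotent group of Hirsch
length $n$. Gul and Wei{\ss} \cite{GW} ask for better bounds, in terms of
$n$, on the size of a faithful matrix representation of $\Gamma$.

\begin{corollary}
The group $\Gamma$ embeds in the group of $d\times d$ upper unitriangular
integer matrices for some $d\le\exp(Cn^{3/4})$.
\end{corollary}

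\begin{proof}
By the Mal'cev correspondence, $\Gamma\subseteq\exp\g$ for a nilpotent Lie
algebra $\g$ of dimension $n$ over $\mathbb Q$. Part~(\ref{Item3}) of the
theorem and Engel's theorem embed $\exp\g$ in the rational unitriangular
matrices of the stated size. Conjugation by
$\operatorname{diag}(m^{d-1},\ldots,m,1)$, for a suitable integer $m$,
clears the denominators of a finite set of generators.
\end{proof}

\paragraph{Example 2.}
Pyber asked whether every group of order $p^n$ has an abelian section of
order at least $p^{cn}$, for an absolute constant $c>0$
\cite[Problem 14.76]{Kourovka}. The derived series only gives an exponent
of order $n/\log n$. For Lie algebras in characteristic $0$ the answer is
affirmative.

\begin{corollary}\label{sections}
A nilpotent Lie algebra of dimension $n$ over a field of characteristic $0$
has an ideal $I$ with $\dim I/[I,I]\ge n/64$.
\end{corollary}

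\begin{proof}
By part~(\ref{Item1}) of the theorem, $N(2^{-31})\le n/2$. The interval
$(2^{-31},2]$ is the union of $32$ intervals $(t,2t]$, so one of these
contains at least $n/64$ weights. For $I=\g_{>t}$ we have
$[I,I]\subseteq\g_{>2t}$.
\end{proof}

For fixed $n$, Corollary~\ref{sections} is a first order statement about
the field. It therefore holds over $\mathbb F_p$ when $p$ is large in terms
of $n$. The Lazard correspondence then gives Pyber's bound for groups of
order $p^n$ and exponent $p$, for these $p$. We obtain nothing for a fixed
prime and large $n$.

\paragraph{Example 3.}
The exponent $1/3$ in Lemma~\ref{count} is the best possible. Let $W$ be
the irreducible $\mathfrak{sl}_2$-module of dimension $\ell\ge2$, with
raising operator $E$ and with an inner product for which $E^*$ is the
lowering operator. Then $\|E\|^2=(\ell^3-\ell)/6$. On the orthogonal sum
$\C x\oplus W$, with $x$ a unit vector, put $[x,v]=cEv$ and $[W,W]=0$,
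where $c>0$. Equation~(\ref{SolitonEquation}) holds with
\[
Dx=(1-c^2\|E\|^2)x,\qquad D|_W=1+c^2[E,E^*].
\]
This $D$ is a derivation when $1-c^2\|E\|^2=2c^2$. The weight of $x$ is
then $t=12/(\ell^3-\ell+12)$. An orthogonal sum of copies of this soliton,
of total dimension $n$, has at least $n/(\ell+1)$ weights equal to $t$.

\paragraph{Example 4.}
Let $\g$ have a basis $y_1,\ldots,y_n$ with $[y_i,y_j]=(j-i)y_{i+j}$, where
$y_l=0$ for $l>n$. A subalgebra of codimension $r\le n-2$ contains elements
$u$ and $v$ whose lowest terms are $y_i$ and $y_j$, with $i<j\le r+2$.
Moreover $(\ad u)^sv\ne0$ if $j+si\le n$. Hence a subalgebra of class at
most $s$ has codimension greater than $n/(s+1)-2$. The exponent $1/3$ in
part~(\ref{Item2}) of the theorem therefore cannot be replaced by any
number greater than $1$.

Now take any weighting of this algebra with weights in $(0,2]$, and suppose
$m=\lfloor\sqrt n\rfloor\ge2$. The ideal $\g_{>2/m}$ has class at most
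$m-1$, so at least $m-2$ weights are at most $2/m$. All squarefree
monomials in $m-2$ of the corresponding variables lie in $J^\perp$, so
$\dim J^\perp\ge2^{m-2}$. Thus no choice of weights in
Lemma~\ref{realization} can lower the exponent $3/4$ below $1/2$. We do not
know whether $1/2$ can be reached.

\end{document}
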